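\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\usepackage[left=3.4cm, right=3.4cm, top=3cm, bottom=3cm]{geometry}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\PP}{{\mathbb P}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmh}{Main Theorem}
\newtheorem*{cob}{[Coboundary $\Rightarrow$ conjugacy] Lemma}
\numberwithin{equation}{section}

\begin{document}

\title{Geodesic flows and rotational symmetry of two-tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

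\begin{abstract}
We show that the marked length spectrum of a Riemannian two-torus does not detect rotational symmetry, and that the smooth conjugacy class of its geodesic flow does not either. Arbitrarily $C^\infty$-close to any flat metric we construct a metric without Killing fields whose geodesic flow is smoothly conjugate to that of a torus of revolution. Its stable norm has a single pair of corners.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This paper concerns the relation between the Aubry--Mather theory of a Riemannian two-torus and its symmetries. Let $g$ be a smooth metric on $\T^2=\C/\Lambda$. For $h\in\Lambda$, let $\|h\|_g$ be the least length of a closed curve in the class $h$. This function is the \textit{marked length spectrum} of $g$. It extends to a norm on the plane, called the \textit{stable norm} \cite{Hedlund,Bangert88}. By results of Mather \cite{Mather} and Bangert \cite{Bangert94}, the stable norm is differentiable in every irrational direction, and it is differentiable in a rational direction exactly when the shortest closed geodesics with that direction foliate the torus. Together with Hopf's theorem \cite{Hopf}, this gives a rigidity statement: if the stable norm has no corner, then $g$ is flat \cite{Bangert94}.

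Corners come in opposite pairs, so the next case is that of a single pair. The standard examples are the non-flat \textit{tori of revolution}
$$
g_0=\lambda(y)^2(dx^2+dy^2),
$$
that is, the non-flat metrics with a nonzero Killing field. One may ask whether these metrics, like the flat ones, can be recognized from their dynamics. There are three versions of the question, with increasingly strong hypotheses.
\begin{enumerate}
\item[(Q1)] If the stable norm of $g$ has one pair of corners, must $g$ have a Killing field?
\item[(Q2)] Must it have one if $g$ has the marked length spectrum of a torus of revolution?
\item[(Q3)] Must it have one if the geodesic flow of $g$ is smoothly conjugate to that of a torus of revolution?
\end{enumerate}
The metric itself cannot be recovered, since the stable norm of $g_0$ depends only on the distribution of the values of $\lambda$ (see Lemma \ref{lem stable}, and \cite{AM} for spheres of revolution). But rearranging $\lambda$ preserves the symmetry, so it does not answer these questions.

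The questions are part of the rigidity problem for \textit{Liouville metrics} $(f_1(x)+f_2(y))(dx^2+dy^2)$, which have long been conjectured to be the only integrable metrics on $\T^2$ (see \cite{BKF,Henheik}). For a large class of conformal deformations of Liouville metrics, Henheik \cite{Henheik} proved that the preservation of rational invariant tori forces the deformed metric to be Liouville. Henheik, Kaloshin, Li and Vig \cite{HKLV} proved that Laplace isospectral conformal deformations of generic Liouville metrics are trivial if they are linear in the parameter. Their proof also passes through the length spectrum and the rational tori. In the other direction, Corsi and Kaloshin \cite{CK} constructed a non-Liouville metric which is integrable in an open part of the phase space. For convex billiards, a full family of invariant curves does force the expected geometry, namely an ellipse \cite{KS,OpenAI}.

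We prove that the answer to (Q3), and with it the answer to (Q1) and (Q2), is negative. This is already so for small conformal deformations of nearly flat tori.\\

\textbf{Main Theorem.} Every $C^\infty$-neighborhood of every flat metric on $\T^2$ contains a torus of revolution $g_0$ and a smooth conformal deformation $(g_s)$ of $g_0$ with the following properties. The geodesic flows of all the $g_s$ are smoothly conjugate, with time preserved. The $g_s$ have the same stable norm, and it has exactly one pair of corners. For $s\neq0$ the metric $g_s$ has no Killing field, is not a Liouville metric, and has no nontrivial first integral which is real-analytic in the momenta.\\

The precise statement, given in Section \ref{sec main}, covers a $C^2$-dense set of tori of revolution. It shows that no invariant of the geodesic flow characterizes either the tori of revolution or the Liouville metrics. In particular, a smooth deformation of a Liouville metric can preserve every invariant torus and the length of every closed geodesic, and still leave the Liouville class.

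We modify $g_0$ in a thin annulus of constant positive curvature, which we replace by a piece of a Zoll surface without rotational symmetry. The use of Zoll pieces to produce non-isometric manifolds with conjugate geodesic flows goes back to Croke and Kleiner \cite{CrKl}. Zoll spheres without symmetry were first obtained by Guillemin \cite{Guillemin}. We need more than their existence: the new metric must be unchanged outside the annulus, and every geodesic which enters the annulus must leave it exactly as before. To achieve this we use the holomorphic discs of LeBrun and Mason \cite{LM1,LM2}. Their method deforms the space of geodesics rather than the metric, and we deform it only along geodesics which are trapped in the annulus. We prove directly all that is needed from their construction.

\section{Tori of revolution and their stable norms}

\subsection{Geodesic flows in conformal coordinates}

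We write $\zeta=x+iy$ for the coordinate on $\T^2=\C/\Lambda$. Let $g=\lambda^2|d\zeta|^2$, where $\lambda$ is a smooth positive function. We identify the unit tangent bundle with $M:=\T^2\times\R/2\pi\Z$ by recording the angle $\psi$ that a vector makes with $\partial_x$. The geodesic vector field $X$ is the Reeb field of the contact form
$$
\alpha:=\lambda\,(\cos\psi\,dx+\sin\psi\,dy).
$$
In other words, $\alpha(X)=1$ and $X$ spans the kernel of $d\alpha$. A \textit{first integral} is a continuous function $F\colon M\to\R$ which is constant along the orbits of $X$. A nonzero Killing field gives a nonconstant first integral which is a trigonometric polynomial of degree one in $\psi$. A Liouville metric has one of degree at most two.

For a torus of revolution we take $\Lambda=\Z\ell\oplus\Z(\ell'+iY)$, with $\ell,Y>0$ and $\ell'\in\R$, and a $Y$-periodic function $\lambda=\lambda(y)$. The Killing field $\partial_x$ gives the Clairaut integral
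$$
p:=\lambda(y)\cos\psi .
$$
Set $m:=\min\lambda$, and
$$
J(c):=\frac1Y\int_0^Y\sqrt{\lambda(y)^2-c^2}\,dy,\qquad |c|\le m .
$$
The function $J$ is even, continuous and strictly concave. For $|c|<m$, the set
$$
\Gamma_c:=\{p=c,\ \sin\psi>0\}
$$
is an invariant graph over $\T^2$. Along its geodesics, $x$ increases by $-YJ'(c)$ while $y$ increases by $Y$. As $J'$ is strictly monotone, the flow on $\Gamma_c$ is minimal for a dense set of $c$. By continuity we obtain the following.

\begin{lemma}\label{lem constant}
Every first integral of a torus of revolution is constant on each graph $\Gamma_c$, $|c|<m$.
\end{lemma}

\subsection{The stable norm}

The next computation is classical.

\begin{lemma}\label{lem stable}
The stable norm of a torus of revolution $g_0$ is
\begin{equation}\label{eq stable}
\|a+ib\|_{g_0}=\max_{|c|\le m}\big(ca+|b|J(c)\big).
\end{equation}
It is differentiable where $b\ne0$. If $\lambda$ is not constant, it is not differentiable where $b=0$.
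\end{lemma}

\begin{proof}
It suffices to prove \eqref{eq stable} for $a+ib\in\Lambda$ with $b\geq0$. For $|c|\le m$, the closed form $c\,dx+\sqrt{\lambda^2-c^2}\,dy$ has unit norm, and its integral over a curve in the class $a+ib$ is $ca+bJ(c)$. This gives the lower bound. If $b=0$, the bound is attained by a parallel on which $\lambda=m$.

Let $b>0$ and $|c|<m$. A geodesic of $\Gamma_c$ which starts on that parallel and rises by $b$ has horizontal displacement $a_c:=-bJ'(c)$ and length $ca_c+bJ(c)$. If $a=a_c$ for some $c$, this geodesic is closed and attains the bound. Otherwise we may assume, by symmetry, that $a>a_c$ for all $c$. Closing the geodesic along the parallel gives a curve of length
$$
ca_c+bJ(c)+m(a-a_c)\le ma+bJ(c),\qquad 0\le c<m .
$$
Letting $c\to m$ proves \eqref{eq stable}.

For $b\neq0$ the maximum is attained at a unique $c$, so the norm is differentiable there. Finally, $\|a+ib\|_{g_0}\ge m|a|+|b|J(m)$, with equality for $b=0$, and $J(m)>0$ unless $\lambda$ is constant.
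\end{proof}

\subsection{Resonant zones}

\begin{defi}
A torus of revolution has a \emph{resonant zone} if there are $y_*\in\R$ and $k>0$ such that
$$
\lambda(y)=\lambda(y_*)\sech\big(k(y-y_*)\big)\ \text{ for $y$ near $y_*$},\qquad\text{and}\qquad k\ell\in2\pi\Q .
$$
We call the parallel $\{y=y_*\}$ its \emph{equator}.
\end{defi}

The metric has constant positive curvature near the equator. The arithmetic condition says that the geodesics which stay close to the equator are all closed.

\begin{lemma}\label{lem dense}
Tori of revolution with a resonant zone are $C^2$-dense among all tori of revolution. Every flat torus is a $C^\infty$-limit of them.
\end{lemma}

\begin{proof}
Let $\theta$ be a smooth function with values in $[0,1]$, supported in $(-Y/2,Y/2)$ and equal to $1$ near $0$. We define profiles on $[-Y/2,Y/2]$ and extend them periodically.

After a rotation of the plane, a flat torus is a torus of revolution with $\lambda=1$. For $k=2\pi/(q\ell)$ with $q\geq1$ an integer, the profile $1+\theta(y)(\sech ky-1)$ has a resonant zone. It tends to $1$ in $C^\infty$ as $q\to\infty$.

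For a general profile $\lambda$, we may assume that the maximum is at $0$, and write $\lambda''(0)=-k_0^2\lambda(0)$ with $k_0\ge0$. Choose $k>0$ close to $k_0$ with $k\ell\in2\pi\Q$, and set $e(y):=\lambda(0)\sech ky-\lambda(y)$. Then $e(0)=e'(0)=0$ and $e''(0)=\lambda(0)(k_0^2-k^2)$. Hence, for small $\varepsilon>0$, the profile $\lambda(y)+\theta(y/\varepsilon)e(y)$ has a resonant zone, and its $C^2$-distance from $\lambda$ is $O(|k-k_0|+\varepsilon)$.
\end{proof}

\section{Main Theorem}\label{sec main}

For a family of conformal metrics $g_s=\lambda_s^2|d\zeta|^2$, we denote by $\alpha_s$ and $X_s$ the corresponding contact forms and geodesic vector fields on $M$. In view of Lemma \ref{lem dense}, the theorem stated in the introduction follows from the next one.

\begin{thmh}
Let $g_0$ be a torus of revolution with a resonant zone, and let $\mathcal U$ be any neighborhood of its equator. There exist $s_0>0$ and a smooth family $(g_s)_{|s|<s_0}$ of $C^\infty$ metrics, conformal to $g_0$ and equal to $g_0$ outside $\mathcal U$, such that:
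\begin{enumerate}
\item\label{one} there is a smooth isotopy $(\Psi_s)$ of $M$, with $\Psi_0=\mathrm{id}$ and $\Psi_s=\mathrm{id}$ over $\T^2\setminus\mathcal U$, such that $\Psi_s^*\alpha_s=\alpha_0$; in particular $(\Psi_s)_*X_0=X_s$;
\item\label{two} $g_s$ and $g_0$ have the same stable norm, which is differentiable in all directions except $\pm\ell$;
\item\label{three} for $s\ne0$, every first integral of $g_s$ which is real-analytic on each fiber of $M\to\T^2$ is constant. In particular, $g_s$ has no nonzero Killing field and is not a Liouville metric.
\end{enumerate}
\end{thmh}

The proof has three steps.
\begin{enumerate}
\item The oriented great circles of the round sphere form a real surface $N_0$ in a complex symplectic surface. We push $N_0$ in an imaginary direction, only along great circles close to the equator, and obtain a surface $N_s$ (Subsection \ref{sub space}).
\item Holomorphic discs with boundary on $N_s$ define the conformal factor $\lambda_s$. The same discs show that $\partial_s\log\lambda_s$ is a coboundary of the geodesic flow (Subsections \ref{sub discs} and \ref{sub metric}).
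\item The Clairaut integral extends meromorphically to the discs, but it is no longer real on $N_s$. This excludes analytic first integrals (Subsection \ref{sub proof}).
\end{enumerate}

\begin{remark}
$\bullet$ The flow of $g_s$ has the smooth first integral $p\circ\Psi_s^{-1}$. It is therefore completely integrable, with the same invariant tori and singular leaves as $g_0$ up to diffeomorphism.

$\bullet$ When $k\ell\in2\pi\Z$, the phenomenon has a simple geometric explanation. The zone then covers an equatorial annulus of a round sphere, say of radius one. Let $t$ and $\vartheta$ be latitude and longitude about a slightly tilted axis. Near the tilted equator, replace the round metric by the Zoll metric $(1+s\,h(t))^2dt^2+\cos^2t\,d\vartheta^2$, where $h$ is odd and has small support \cite[Chapter 4]{Besse}. Since $h$ is odd, a geodesic which crosses the tilted band leaves it at the same point, direction and time as before. Yet the band breaks the symmetry about the original axis. This picture is not available near flat metrics, where $k\ell$ is small and the translates of the band cross one another. We do not use it below.
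\end{remark}

\section{Holomorphic discs \& conjugacy of geodesic flows}

We translate and rescale $\zeta$, and multiply $g_0$ by a constant, so that
$$
\lambda(y)=\sech y\quad\text{for }|y|\le y_0,\qquad\qquad \ell\in\frac{2\pi}q\,\Z,
$$
for some integer $q\ge1$ and some $0<y_0<Y/2$ with $\{|y|\le y_0\}\subset\mathcal U$. The map $\zeta\mapsto e^{i\zeta}$ is a local isometry from $(\C,\sech^2y\,|d\zeta|^2)$ to the round unit sphere $\PP^1=\C\cup\{\infty\}$. We fix
$$
0<y_1<y_0,\qquad c_1:=\sech y_1,\qquad c_1<c_2<1 .
$$
Note that $m<c_1$.

\subsection{Deforming the space of geodesics}\label{sub space}

Consider the complex surface $Q:=\{(\xi,\eta)\in\PP^1\times\PP^1:\xi\ne\eta\}$. It carries the closed holomorphic $2$-form and the holomorphic function
$$
\Omega:=-2i\,\frac{d\xi\wedge d\eta}{(\xi-\eta)^2},\qquad C:=\frac{\eta+\xi}{\eta-\xi}.
$$
Both are invariant under the rotations $(\xi,\eta)\mapsto(e^{it}\xi,e^{it}\eta)$. Both change sign under the \textit{swap} $(\xi,\eta)\mapsto(\eta,\xi)$. Let $N_0\subset Q$ be the graph of the antipodal map $\kappa_0(\xi):=-1/\bar\xi$. One should think of a point of $N_0$ as the ordered pair of poles of an oriented great circle.

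On the open set $\{|\re C|<1\}$ we use the holomorphic coordinates $(C,\Sigma)$, with $\Sigma\in\C/2\pi\Z$, given by
$$
\xi=re^{i\Sigma},\qquad \eta=-r^{-1}e^{i\Sigma},\qquad r:=\sqrt{\frac{1-C}{1+C}}\quad(\re r>0).
$$
A direct computation gives
$$
\Omega=-\frac{4}{(r+r^{-1})^2}\,\frac{dr}r\wedge d\Sigma=dC\wedge d\Sigma .
$$
In these coordinates the swap is $(C,\Sigma)\mapsto(-C,\Sigma+\pi)$, and the rotations are the real translations of $\Sigma$. Apart from the two points where $\xi\in\{0,\infty\}$, the surface $N_0$ is the set where $(C,\Sigma)=(c,\sigma)$ is real.

Let $\chi\colon\R\to\R$ be smooth, positive on $(c_1,c_2)$ and zero elsewhere. Set
$$
w(c,\sigma):=\chi(c)\cos q\sigma-\chi(-c)\cos q(\sigma+\pi).
$$
This function is $2\pi/q$-periodic in $\sigma$, and $w(-c,\sigma+\pi)=-w(c,\sigma)$. We let $N_s$ be the image of $N_0$ under the map
\begin{equation}\label{eq Ns}
(c,\sigma)\mapsto(C,\Sigma)=\big(c+is\,\partial_\sigma w,\ \sigma-is\,\partial_cw\big).
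\end{equation}
This map is the identity for $|c|\le c_1$ and for $|c|\ge c_2$, so it extends smoothly to the two missing points.

\begin{lemma}\label{lem Ns}
The restriction of $\Omega$ to $N_s$ is real. For small $s$, the surface $N_s$ is the graph of a smooth involution $\kappa_s$ of $\PP^1$. This involution depends smoothly on $s$ and commutes with multiplication by $e^{2\pi i/q}$.
\end{lemma}

\begin{proof}
The imaginary part of the pullback of $dC\wedge d\Sigma$ by \eqref{eq Ns} is
$$
s\big(d(\partial_\sigma w)\wedge d\sigma-dc\wedge d(\partial_cw)\big)=s\,d(dw)=0 .
$$
For small $s$, the compact surface $N_s$ is $C^1$-close to $N_0$, so it is the graph of a smooth map $\kappa_s$. By the two symmetries of $w$, it is invariant under the swap and under the rotation by $2\pi/q$. The first invariance says that $\kappa_s$ is an involution, and the second that it commutes with the rotation.
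\end{proof}

\subsection{A family of holomorphic discs}\label{sub discs}

Let $\D\subset\C$ be the unit disc, with coordinate $\mu$. For $\zeta=x+iy\in\C$, consider the rotation of the sphere
$$
R_\zeta(\mu):=e^{ix}\,\frac{e^{-y}-\mu}{1+e^{-y}\mu}.
$$
It maps $\D$ onto the hemisphere centered at $R_\zeta(0)=e^{i\zeta}$, and $R_\zeta'(0)=-2e^{i\zeta}\cosh y$. The disc $\mu\mapsto(R_\zeta(\mu),R_\zeta(-\mu))$ has its boundary on $N_0$, and
\begin{equation}\label{eq round}
C\big(R_\zeta(\mu),R_\zeta(-\mu)\big)=\frac{\mu+\mu^{-1}}{2}\,\sech y .
\end{equation}
For $\mu=e^{i\psi}$, this is the Clairaut integral of the round metric. These discs persist when $N_0$ is replaced by $N_s$.

\begin{prop}\label{prop discs}
There exist $s_0>0$, a smooth map $\xi_s(\zeta,\mu)\in\PP^1$ and a smooth function $\lambda_s(\zeta)>0$, defined for $|s|<s_0$, $\zeta\in\C$ and $\mu\in\overline\D$, such that:
\begin{enumerate}
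\item[(a)] $\xi_s$ is holomorphic in $\mu\in\D$, with $\xi_s(\zeta,0)=e^{i\zeta}$ and $\partial_\mu\xi_s(\zeta,0)=-2e^{i\zeta}/\lambda_s(\zeta)$;
\item[(b)] the point $\beta_s(\zeta,\mu):=\big(\xi_s(\zeta,\mu),\xi_s(\zeta,-\mu)\big)$ belongs to $Q$ if $\mu\neq0$, and to $N_s$ if $|\mu|=1$;
\item[(c)] $\xi_s(\zeta+2\pi/q,\mu)=e^{2\pi i/q}\xi_s(\zeta,\mu)$ and $\lambda_s(\zeta+2\pi/q)=\lambda_s(\zeta)$;
\item[(d)] if $s=0$ or $|y|\ge y_1$, then $\xi_s(\zeta,\cdot)=R_\zeta$ and $\lambda_s(\zeta)=\sech y$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $G$ be the compact group of rotations of $\PP^1$. Its elements commute with $\kappa_0$. Hence, for small $s$, for $R\in G$ and for $\frac12\le|v|\le2$, we can write
$$
R^{-1}\kappa_sR(v)=-e^{K(s,R,v)}/\bar v,
$$
where $K$ is smooth and vanishes for $s=0$.

Let $\mathcal H$ be the space of holomorphic functions on $\D$ with boundary values in the Sobolev space $H^1(\partial\D)$. For small $a,b\in\mathcal H$, set $f_1:=\mu e^{a}$ and $f_2:=-\mu e^{b}$. The boundary condition $f_2=R^{-1}\kappa_sR(f_1)$ is equivalent to
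\begin{equation}\label{eq RH}
\bar a+b=K(s,R,\mu e^{a})\qquad\text{on }\partial\D .
\end{equation}
By Fourier series, $(a,b)\mapsto\bar a+b$ is a real-linear isomorphism from $\{(a,b)\in\mathcal H^2:\im a(0)=0\}$ onto $H^1(\partial\D)$. The right side of \eqref{eq RH} is a smooth $H^1$-valued function of $(s,R,a)$ which vanishes for $s=0$. By the implicit function theorem and the compactness of $G$, there are $s_0,\varepsilon>0$ such that, for $|s|<s_0$ and $R\in G$, equation \eqref{eq RH} has exactly one solution $(a_{s,R},b_{s,R})$ of norm less than $\varepsilon$ with $\im a_{s,R}(0)=0$. This solution is a smooth function of $(s,R)$ with values in $\mathcal H^2$, and it is $O(s)$. We decrease $s_0$ below when necessary.

We next prove smoothness up to the boundary. Write $Re^{it}$ for the rotation $v\mapsto R(e^{it}v)$. Since $K(s,Re^{it},v)=K(s,R,e^{it}v)$, uniqueness gives
$$
a_{s,R}(e^{it})=a_{s,Re^{it}}(1).
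$$
Evaluation at $1$ is a bounded functional on $\mathcal H$, so the right side is smooth in $(s,R,t)$. Thus the boundary values of $a_{s,R}$ are jointly smooth, and so is their holomorphic extension to $\overline\D$.

We claim that $f_2(\mu)=f_1(-\mu)$. Let $t:=\im b(0)$ and $\tau:=-e^{-it}$. As $\kappa_s$ is an involution, the pair
$$
\big(f_2(\tau\mu),f_1(\tau\mu)\big)=\big(\mu e^{b(\tau\mu)-it},\,-\mu e^{a(\tau\mu)-it}\big)
$$
satisfies the same boundary condition as $(f_1,f_2)$. Its exponents are $O(s)$, and the first one is real at $0$. By uniqueness, $f_1(\mu)=f_2(\tau\mu)$ and $f_2(\mu)=f_1(\tau\mu)$. Then $f_1(\mu)=f_1(\tau^2\mu)$, and $f_1'(0)\neq0$ gives $\tau^2=1$. Since $\tau$ is close to $-1$, we get $\tau=-1$, as claimed.

Now take $R=R_\zeta$ and set
$$
\xi_s(\zeta,\mu):=R_\zeta\big(\mu e^{a(\mu)}\big),\qquad \lambda_s(\zeta):=e^{-a(0)}\sech y,\qquad a:=a_{s,R_\zeta}.
$$
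Property (a) is immediate. Property (b) follows from the claim, together with the fact that $f_1(\mu)-f_1(-\mu)=\mu(e^{a(\mu)}+e^{a(-\mu)})$ vanishes only at $0$ when $a$ is small. Since $R_{\zeta+2\pi/q}=e^{2\pi i/q}R_\zeta$, Lemma \ref{lem Ns} shows that equation \eqref{eq RH} is the same for $\zeta$ and for $\zeta+2\pi/q$. This gives (c).

Finally, if $|y|\ge y_1$, then by \eqref{eq round} the boundary of the round disc lies in $N_0\cap\{|C|\le c_1\}$, which is contained in $N_s$. In that case, as for $s=0$, the solution of \eqref{eq RH} is $a=b=0$. This gives (d).
\end{proof}

\subsection{The metrics associated to the discs}\label{sub metric}

We now regard $\beta=\beta_s(\zeta,\mu)$ as a map from $B\times(\overline\D\setminus\{0\})$ to $Q$, where $B:=(-s_0,s_0)\times\C$ has coordinates $(s,x,y)$. In this subsection, $d$ includes differentiation in $s$ unless $s$ is said to be fixed. Define
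$$
\alpha:=\frac{\lambda_s(\zeta)}2\big(\mu^{-1}d\zeta+\mu\,d\bar\zeta\big).
$$
For fixed $s$ and $\mu=e^{i\psi}$, this is the contact form $\alpha_s$ of the metric $\lambda_s^2|d\zeta|^2$ on $\C$.

We call a function \textit{regular} if it is smooth on $B\times\overline\D$ and holomorphic in $\mu\in\D$. We call a differential form regular if it is a combination of products of $ds,dx,dy,d\mu$ with regular coefficients. The differential of a regular form is regular.

\begin{prop}\label{prop form}
There is a regular function $U$, vanishing at $\mu=0$, such that
\begin{equation}\label{eq form}
\beta^*\Omega=d\alpha+dU\wedge ds .
\end{equation}
It is $2\pi/q$-periodic in $x$ and vanishes for $|y|\ge y_1$.
\end{prop}

\begin{proof}
Let $\rho:=\beta^*\Omega-d\alpha$. Away from $\mu=0$, the form $\rho$ contains no $d\bar\mu$ and its coefficients are holomorphic in $\mu$. We check that it is also regular at $\mu=0$. With $S:=(\xi+\eta)/2$ and $\Delta:=(\xi-\eta)/2$, we have $\Omega=d(i\,dS/\Delta)$. By Proposition \ref{prop discs}(a), near $\mu=0$,
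$$
S\circ\beta=e^{i\zeta}+\mu^2h_1,\qquad \Delta\circ\beta=-\frac{2e^{i\zeta}}{\lambda_s}\,\mu\,(1+\mu^2h_2),
$$
where $h_1,h_2$ are smooth and holomorphic in $\mu$. Hence $\beta^*(i\,dS/\Delta)$ differs from $\lambda_s\,d\zeta/(2\mu)$ by a form which is regular near $\mu=0$. The same is true of $\alpha$. Thus $\rho$ is a closed regular $2$-form. Its pullback under $\mu\mapsto-\mu$ is $-\rho$, because the swap reverses $\Omega$.

Write $\rho=d\mu\wedge\rho_1+\rho_2$, where $\rho_1$ and $\rho_2$ do not contain $d\mu$. Integrating the coefficients of $\rho_1$ from $0$ to $\mu$ gives a regular $1$-form
$$
\nu=U\,ds+\nu_1\,dx+\nu_2\,dy
$$
whose coefficients vanish at $\mu=0$. The form $\rho-d\nu$ is closed and does not contain $d\mu$, so it does not depend on $\mu$. It therefore equals $\rho_2|_{\mu=0}$, which is zero since $\rho$ is odd. Hence $\rho=d\nu$.

Now fix $s$ and restrict to $\mu=e^{i\psi}$. There $\alpha$ is real, and $\beta^*\Omega$ is real by Lemma \ref{lem Ns}. So the functions
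$$
\rho(\partial_\psi,\partial_x)=i\mu\,\partial_\mu\nu_1,\qquad \rho(\partial_\psi,\partial_y)=i\mu\,\partial_\mu\nu_2
$$
are real on $\partial\D$. They are holomorphic in $\D$ and vanish at $0$, so they vanish identically. Hence $\nu_1=\nu_2=0$, which is \eqref{eq form}.

By Proposition \ref{prop discs}(c), the form $\rho$ is $2\pi/q$-periodic in $x$, and so is $U$. For $|y|\geq y_1$, neither $\beta$ nor $\lambda_s$ depends on $s$. There $\partial_\mu U=\rho(\partial_\mu,\partial_s)=0$, so $U=0$.
\end{proof}

\begin{corollary}\label{cor}
Fix $s$, let $X_s$ be the geodesic vector field of $\lambda_s^2|d\zeta|^2$ on $\C\times\partial\D$, and let $u_s$ be the restriction of $\re U$ to $\{s\}\times\C\times\partial\D$. Then:
\begin{enumerate}
\item[(a)] $\beta_s\colon\C\times\partial\D\to N_s$ is a submersion, and it is constant along the orbits of $X_s$;
\item[(b)] $X_su_s=\partial_s\log\lambda_s$.
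\end{enumerate}
\end{corollary}

\begin{proof}
For fixed $s$, equation \eqref{eq form} reads $\beta_s^*(\Omega|_{N_s})=d\alpha_s$. The right side has rank two and its kernel is spanned by $X_s$. As $N_s$ has dimension two, the differential of $\beta_s$ has rank exactly two, and its kernel is spanned by $X_s$. This is (a).

Next, evaluate \eqref{eq form} on the pair $(\partial_s,X_s)$. The left side vanishes by (a), so
$$
0=(\partial_s\alpha_s)(X_s)-X_sU=\partial_s\log\lambda_s-X_sU .
$$
Taking real parts gives (b).
\end{proof}

\subsection{Proof of the Main Theorem}\label{sub proof}

The functions $\lambda_s$ and $u_s$ are $\ell$-periodic in $x$. For $|y|\ge y_1$ they equal $\sech y$ and $0$, respectively. We keep them on the zone $\{|y|\le y_0\}\subset\T^2$, and extend them to the rest of the torus by $\lambda(y)$ and by $0$. This defines a smooth family of metrics $g_s=\lambda_s^2|d\zeta|^2$ on $\T^2$, starting at $g_0$ and equal to $g_0$ outside $\mathcal U$. It also defines smooth functions $u_s$ on $M$ with $X_su_s=\partial_s\log\lambda_s$ everywhere.

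Point \eqref{one} now follows from the next lemma, which is the usual argument of Gray \cite{Gray} and Moser.

\begin{cob}
Let $g_s=\lambda_s^2|d\zeta|^2$ be a smooth family of metrics on $\T^2$. Suppose that $\partial_s\log\lambda_s=X_su_s$ for a smooth family of functions $u_s\colon M\to\R$. Then there is a smooth isotopy $\Psi_s$ of $M$ with $\Psi_0=\mathrm{id}$ and $\Psi_s^*\alpha_s=\alpha_0$. It is the identity on the closure of any open set where all the $u_s$ vanish.
\end{cob}

\begin{proof}
The form $du_s-(X_su_s)\alpha_s$ vanishes on $X_s$. Hence there is a unique vector field $Z_s$ with$$
\alpha_s(Z_s)=-u_s,\qquad \iota_{Z_s}d\alpha_s=du_s-(X_su_s)\alpha_s .
$$
By Cartan's formula, $\mathcal L_{Z_s}\alpha_s=-(X_su_s)\alpha_s=-\partial_s\alpha_s$. So the isotopy generated by $Z_s$ satisfies $\partial_s(\Psi_s^*\alpha_s)=0$. Moreover, $Z_s=0$ wherever $u_s$ and $du_s$ vanish.
\end{proof}

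The map $\Psi_s$ is isotopic to the identity and conjugates the two flows with their time parameter. It therefore induces a bijection between the closed geodesics of $g_0$ and those of $g_s$ which preserves lengths and free homotopy classes. Together with Lemma \ref{lem stable}, this proves point \eqref{two}. Point \eqref{three} is the following statement.

\begin{prop}
Let $s\neq0$. If $F$ is a first integral of $g_s$ and $F(\zeta,\cdot)$ is real-analytic for every $\zeta$, then $F$ is constant.
\end{prop}

\begin{proof}
By Lemma \ref{lem constant} applied to $F\circ\Psi_s$, there is a function $P\colon(-m,m)\to\R$ such that
\begin{equation}\label{eq graphs}
F=P(c)\quad\text{on }\Psi_s(\Gamma_c),\qquad |c|<m .
\end{equation}
We will extend $P$ holomorphically, and then show that it is real on an open subset of $\C$.

\smallskip
\textit{Step 1: the unperturbed fibers.} Over $\{y_1\le y\le y_0\}$ we have $\Psi_s=\mathrm{id}$. There \eqref{eq graphs} gives
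\begin{equation}\label{eq arc}
F(x+iy,\psi)=P(\sech y\cos\psi)\qquad\text{for $\psi$ near $\pi/2$}.
\end{equation}
By analyticity in $\psi$, the function $F_1(\psi):=F(x+iy_1,\psi)$ does not depend on $x$. The formula $P(c_1\cos\psi)=F_1(\psi)$, for $0<\psi<\pi$, extends $P$ to a real-analytic function on $(-c_1,c_1)$.

For $y_1<y\le y_0$ we have $\sech y<c_1$. Both sides of \eqref{eq arc} are then analytic on the whole circle, so they agree for all $\psi$. In particular, $F$ is even in $\psi$ on these fibers. By continuity, $F_1$ is even.

An even, $2\pi$-periodic, real-analytic function is a holomorphic function of $\cos\psi$ on a neighborhood of $[-1,1]$. Hence $P$ extends holomorphically to a connected open neighborhood $V\subset\C$ of $[-c_1,c_1]$. By \eqref{eq round},
\begin{equation}\label{eq FPC}
F(\zeta,\psi)=P\big(C(\beta_s(\zeta,e^{i\psi}))\big)\qquad\text{for all }\psi,
\end{equation}
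whenever $\im\zeta=y_1$.

\smallskip
\textit{Step 2: the neighboring fibers.} Let $W:=\{\zeta\in\C:|y-y_1|<\delta\}$. By continuity and periodicity in $x$, we can choose $\delta>0$ so small that:
\begin{itemize}
\item $W\subset\{|y|<y_0\}$, and $C\circ\beta_s$ maps $W\times\partial\D$ into $V$;
\item for $\zeta\in W$ and $\psi$ near $\pi/2$, the geodesic of $g_s$ through $(\zeta,\psi)$ reaches the line $\{y=y_1\}$, forwards or backwards, without leaving $\{|y|<y_0\}$.
\end{itemize}
By Corollary \ref{cor}(a), both sides of \eqref{eq FPC} are constant along such a geodesic segment. So, for each $\zeta\in W$, the identity \eqref{eq FPC} holds on an arc of values of $\psi$.

As functions of $\mu=e^{i\psi}$, both sides extend to functions which are holomorphic in a thin annulus $\{1-\delta'<|\mu|<1\}$ and continuous up to $\partial\D$. Their difference vanishes on a boundary arc, so it vanishes identically by the Schwarz reflection principle. Thus \eqref{eq FPC} holds for all $\zeta\in W$ and all $\psi$.

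\smallskip
\textit{Step 3: $P$ is constant.} Since $F$ is real, Step 2 shows that $P\circ C$ is real on
$$
\mathcal O:=\beta_s(W\times\partial\D)\subset N_s .
$$
This set is open in $N_s$, by Corollary \ref{cor}(a). By \eqref{eq round}, as $x$ varies, the point $\beta_s(x+iy_1,1)$ runs through the whole circle $\{c=c_1\}$ of $N_s$. Hence there is $c_3\in(c_1,c_2)$ such that $\mathcal O$ contains all the points \eqref{eq Ns} with $c_1<c<c_3$. At these points,
$$
C=c-isq\,\chi(c)\sin q\sigma .
$$
As $s\ne0$ and $\chi(c)>0$, the set $C(\mathcal O)\subset V$ has nonempty interior in $\C$. The holomorphic function $P$ is real on this set, so it is constant.

\smallskip
\textit{Step 4: $F$ is constant.} By \eqref{eq graphs}, $F$ is now constant on the open set $\Psi_s\big(\bigcup_{|c|<m}\Gamma_c\big)$. This set meets every fiber of $M$. Indeed, $\Gamma_0$ is a graph and $\Psi_s$ is isotopic to the identity, so the projection of $\Psi_s(\Gamma_0)$ to $\T^2$ has degree one. Thus $F$ takes the same value on an open arc of every fiber. By analyticity on the fibers, $F$ is constant on $M$.
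\end{proof}

This completes the proof of the Main Theorem.

\section{Concluding remarks}

The rigidity of stable norms without corners does not extend to stable norms with one pair of corners. For smooth metrics this settles (Q1)--(Q3), globally and also near the flat metrics. Several related questions are not answered by our construction.

\begin{enumerate}
\item Our deformations are supported in an annulus, so they are not real-analytic. We do not know whether every real-analytic metric whose stable norm has one pair of corners has a Killing field.
\item The initial metric $g_0$ has an open set of closed geodesics. Such tori of revolution are $C^2$-dense, but they are not generic, and the Main Theorem is consistent with the results of \cite{Henheik,HKLV}. It would be interesting to know whether every non-flat smooth torus of revolution shares its stable norm with a metric which has no Killing field.
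\item All the metrics $g_s$ are completely integrable. Can a smooth Riemannian metric with the stable norm of a torus of revolution have positive topological entropy?
\item We make no claim about the Laplace spectra of the metrics $g_s$. If the Laplace spectrum does detect rotational symmetry on $\T^2$, then by the Main Theorem any proof of this fact must use spectral information which is not determined by the geodesic flow.
\end{enumerate}

\end{document}
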